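\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{prevA}{Previous results on rates of approximation}
\newtheorem*{prevB}{Previous results on badly approximable points}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Mad}{\mathrm{Mad}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}

\title{On the critical logarithm in Cassels' inhomogeneous Littlewood problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2011, Shapira answered a question of Cassels by showing that almost every pair $(\alpha_1,\alpha_2)$ satisfies $\liminf |q|\,\|q\alpha_1-\gamma_1\|\|q\alpha_2-\gamma_2\|=0$ for all shifts $(\gamma_1,\gamma_2)$. We find the exact rate at which a large set of exceptional shifts appears. For almost every pair, the set
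\[
\Big\{(\gamma_1,\gamma_2):\ \liminf_{|q|\to\infty}|q|\log|q|\,\|q\alpha_1-\gamma_1\|\|q\alpha_2-\gamma_2\|>0\Big\}
\]
has Hausdorff dimension $2$. The dimension drops to $0$ when $\log|q|$ is replaced by any function of smaller order. The full dimension statement is the analogue, for shifts, of the critical case of a conjecture of Badziahin and Velani. We prove it for almost every $m\times n$ matrix with $m+n\ge3$, where the logarithm has exponent $m+n-2$.
\end{abstract}

\section{Introduction}
\subsection{Background}
We study multiplicative Diophantine approximation in which the linear forms are fixed and the shift varies. This is often called twisted approximation. Let $m,n\ge1$ with $d=m+n\ge3$, let $\alpha$ be a real $m\times n$ matrix and let $\gamma\in\R^m$. For an integer vector $q$, put $\Pi(q)=\prod_l\max\{1,|q_l|\}$. Define
\[
L(\alpha,\gamma)=\liminf_{q\in\Z^n,\ |q|\to\infty}\ \Pi(q)\,(\log\Pi(q))^{d-2}\prod_{i=1}^m\|(\alpha q-\gamma)_i\|,
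\]
where $\|\cdot\|$ denotes distance to the nearest integer. Our main object is the set
\[
\Mad(\alpha,c)=\{\gamma\in[0,1]^m: L(\alpha,\gamma)\ge c\}.
\]

The classical case is $m=2$, $n=1$. Cassels \cite{Cassels} asked whether some pair $(\alpha_1,\alpha_2)$ satisfies
\begin{equation}\label{eq:f}
\liminf_{|q|\to\infty}|q|\,f(|q|)\,\|q\alpha_1-\gamma_1\|\|q\alpha_2-\gamma_2\|=0
\end{equation}
with $f=1$ for every $(\gamma_1,\gamma_2)$. The answer is yes, and one would like to know how fast $f$ may grow.

\begin{prevA}\leavevmode
\begin{itemize}
\item Shapira \cite{Shapira}: For almost all $\alpha$, equation \eqref{eq:f} holds with $f=1$ for all $\gamma$.
\item Gorodnik--Vishe \cite{GV}: Here one can take $f$ to be a small positive power of the five times iterated logarithm.
\item Chow--Technau \cite{CT}: If $\gamma$ is fixed in advance, then \eqref{eq:f} holds for almost all $\alpha$ with $f(q)=(\log q)^2$.
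\item Hauke--Shubin--Stefanescu--Zafeiropoulos \cite{HSSZ}, improving on \cite{HJK,CT2}: Fix a typical $\alpha_1$ and any $\gamma_1$. For almost all $\alpha_2$ and all $\gamma_2$, the lower limit in \eqref{eq:f} is finite with $f(q)=\log q$.
\end{itemize}
\end{prevA}

A limitation on $f$ requires a construction of badly approximable points.

\begin{prevB}\leavevmode
\begin{itemize}
\item Bugeaud--Harrap--Kristensen--Velani \cite{BHKV}: For every matrix, the shifts that are badly approximable in the supremum norm have full dimension.
\item Bugeaud--Moshchevitin \cite{BM}, using the method of Peres--Schlag \cite{PS}: For $\gamma=0$ and $f(q)=(\log q)^2$, the pairs $\alpha$ for which \eqref{eq:f} fails have full dimension.
\item Badziahin \cite{Badziahin}, following Badziahin--Velani \cite{BV}: The same is true with $f(q)=\log q\log\log q$.
\end{itemize}
\end{prevB}

Badziahin and Velani \cite{BV} conjectured that in the homogeneous problem full dimension already occurs at $f(q)=\log q$. The corresponding question for shifts is the following.

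\begin{problem}\label{prob}
For almost all $\alpha$, what is the critical growth of $f$ at which the shifts violating \eqref{eq:f} have full dimension? Do such shifts exist for $f(q)=\log q$?
\end{problem}

The usual Cantor set constructions lose a factor $\log\log q$, so they do not reach this rate.

\subsection{Results in this paper}
We solve Problem \ref{prob}. The construction works for matrices of any size, and the converse is proved for pairs.

\subsubsection{Matrices of any size}
\begin{theorem}[main Theorem I]\label{MAIN1}
Let $m,n\ge1$ and $m+n\ge3$. There is a constant $C=C(m,n)$ such that for almost every $m\times n$ matrix $\alpha$ and all $c>0$,
\[
\dimH\Mad(\alpha,c)\ge m-Cc.
\]
In particular, $\{\gamma:L(\alpha,\gamma)>0\}$ has Hausdorff dimension $m$ for almost every $\alpha$.
\end{theorem}

\begin{remark}
Thus the function in the theorem of Gorodnik and Vishe cannot be replaced by $\log q$. The case $m=1$, $n=2$ gives the same limitation for the dual problem.
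\end{remark}

\subsubsection{Pairs of real numbers}
\begin{theorem}[main Theorem II]\label{MAIN2}
Let $m=2$ and $n=1$. There is an absolute constant $c_0>0$ such that for almost every $\alpha$ and all $c>0$, the number $\theta=\dimH\Mad(\alpha,c)$ satisfies
\[
c_0\,c\,\theta^4\le2-\theta.
\]
\end{theorem}

\begin{corollary}\label{COR}
Almost every $\alpha\in\R^2$ has the following properties.
\begin{enumerate}
\item Let $f:\mathbb N\to(0,\infty)$. The set of $\gamma$ for which \eqref{eq:f} fails has Hausdorff dimension $2$ if $\liminf f(q)/\log q>0$. It has Hausdorff dimension $0$ if $f(q)/\log q\to0$.
\item As $c\to0$, we have $2-\dimH\Mad(\alpha,c)\asymp c$.
\end{enumerate}
\end{corollary}

\begin{remark}
Our converse is a statement about dimension. We do not prove that the exceptional set is empty when $f(q)=o(\log q)$. We also make no claim about the homogeneous conjecture in \cite{BV}.
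\end{remark}

\section{Notation}
\begin{itemize}
\item Logarithms and entropies are taken to base $2$. We write $\log^+=\max\{\log,0\}$ and $e(x)=e^{2\pi ix}$.
\item $|q|$: The $\ell^1$ norm of a vector. For a set $E$, $|E|$ is its Lebesgue measure.
\item By periodicity we take $\alpha\in[0,1)^{m\times n}$. Dyadic cubes are half open.
\item $\E_Q$: The Lebesgue average over $Q$. For a function $\phi$ on $Q$, we put $\|\phi\|_2^2=\E_Q|\phi|^2$.
\item A \emph{shape} is a pair $z=(a,j)\in\Z_{\ge0}^n\times\Z_{\ge0}^m$. We attach to it
\[
\kappa=2^{|a|-|j|},\qquad r=\max_i j_i,\qquad s=r+\max_l a_l.
\]
Expressions such as $2^{-a}q$ are understood coordinatewise.
\item $H_z(\alpha)$: The set of $\gamma$ for which some $q\in\Z^n$ satisfies $|q_l|\le2^{a_l}$ for all $l$ and $\|(\alpha q-\gamma)_i\|\le2^{-j_i}$ for all $i$. This condition involves about $r$ binary digits of $\gamma$ and $s$ binary digits of $\alpha$.
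\item A \emph{test function} is a real Schwartz function $\Phi$ on $\R^d$ whose Fourier transform has compact support. Given $\Phi$, we put
\[
F_z(\alpha,\gamma)=\sum_{q\in\Z^n}\sum_{k\in\Z^m}\Phi\big(2^{-a}q,\,2^{j}(\alpha q-\gamma+k)\big).
\]
\item Asymptotic symbols: Constants implied by $O$ and $\ll$ depend only on $m,n$ and the test function.
\end{itemize}

\section{Preliminaries}
For an integer $t\ge2$, let $\D_t$ be the set of $\alpha$ such that
\[
\Pi(h)\prod_{l=1}^n\|(\alpha^Th)_l\|\ge t^{-d-1}\qquad\text{for all }h\in\Z^m\text{ with }0<|h|\le4^t.
\]
Let $\D_t^s$ consist of the matrices that differ from some member of $\D_t$ by at most $2^{-s}$ in each entry.

\begin{lemma}\label{lem:dioph}
Almost every $\alpha$ belongs to $\D_t$ for all large $t$.
\end{lemma}
\begin{proof}
For $h\ne0$ the vector $\alpha^Th$ is uniformly distributed modulo $\Z^n$. Hence $\prod_l\|(\alpha^Th)_l\|<\delta$ holds on a set of measure $O(\delta(\log(2/\delta))^{n-1})$ when $\delta\le1$. Take $\delta=\Pi(h)^{-1}(\log2\Pi(h))^{-d}$. There are $O(2^ii^{m-1})$ vectors with $\Pi(h)\le2^i$, so these measures have sum $O(\sum_i i^{-2})$. Moreover, for almost every $\alpha$ none of the products vanishes. By the Borel--Cantelli lemma, for almost every $\alpha$ the quantity $\Pi(h)(\log2\Pi(h))^d\prod_l\|(\alpha^Th)_l\|$ is bounded away from zero. This implies the lemma.
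\end{proof}

We use the following mean value theorem of Montgomery and Vaughan \cite{MV}.

\begin{lemma}\label{lem:MV}
Let $\lambda_1,\dots,\lambda_k$ be real numbers at mutual distance at least $\Delta$. For every interval $I$ and all complex $c_i$,
\[
\int_I\Big|\sum_ic_ie(\lambda_ix)\Big|^2dx\le(|I|+\Delta^{-1})\sum_i|c_i|^2.
\]
\end{lemma}

\begin{lemma}\label{lem:test}
There is a test function $\Phi^+\ge0$ with $\Phi^+\ge1$ on $[-2d,2d]^d$ and with $\widehat{\Phi^+}$ supported in $[-1,1]^d$. There is a test function $\Phi^-\le 1_{(1/2,1)^d}$ with positive integral.
\end{lemma}
\begin{proof}
Fix a test function $G$ with $G(0)=2$. For small $\epsilon$ we can take $\Phi^+(x)=G(\epsilon x)^2$. Put $x_0=(3/4,\dots,3/4)$. The test function
\[
\Big(\frac1{16}-\sum_i(x_i-3/4)^2\Big)G\big((x-x_0)/\epsilon\big)^2
\]
is positive only inside $(1/2,1)^d$, and its integral is positive for small $\epsilon$. A small positive multiple of it serves as $\Phi^-$.
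\end{proof}

The next lemma is a form of the look-ahead argument used in \cite{PS,BV}. Consider a rooted tree of height $k$ in which all nodes of any given depth less than $k$ have the same even number of children. Suppose that some nodes of depth at least two are \emph{marked}. A node is \emph{bad} if more than $1/64$ of its grandchildren are marked. Nodes without grandchildren are not bad. For a node $I$, let $\beta(I)$ be the sum, over $i\ge0$, of the proportion of bad nodes among the descendants $i$ generations below $I$.

\begin{lemma}\label{lem:tree}
If $\beta(\mathrm{root})<4^{-k}$, then there is a subtree of height $k$ without marked nodes in which every node of depth less than $k$ keeps exactly half of its children.
\end{lemma}
\begin{proof}
Call a node heavy if more than $1/8$ of its children are marked. Call a node $I$ of depth $i$ safe if it is neither marked nor heavy and $\beta(I)<4^{i-k}$. The root is safe.

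Let $I$ be safe, of depth $i<k$. It is not bad, because $\beta(I)<1$. Hence at most $1/8$ of its children are heavy. At most $1/8$ are marked. The mean of $\beta$ over the children equals $\beta(I)$, so at most $1/4$ of them have $\beta\ge4^{i+1-k}$. Thus at least half of the children are safe, and we can build the subtree from the root down.
\end{proof}

Finally, we use Shannon entropy $\mathrm H$ and mutual information $\mathrm I$; see \cite{CoverThomas}. Suppose that an event for a pair of finite random variables has probability zero under their joint law and probability $x$ under the product of their laws. Jensen's inequality shows that their mutual information satisfies
\begin{equation}\label{eq:info}
\mathrm I\ge-\log(1-x)\ge x.
\end{equation}

\section{Outline of the proofs}
To prove Theorem \ref{MAIN1}, we must avoid $H_z(\alpha)$ for all large shapes with $\kappa\asymp cr^{2-d}$. The sum of $\kappa$ over these shapes with given $r$ and $s$ is $O(c/r)$, and $s$ takes $O(r)$ values. If one builds $\gamma$ digit by digit, then all values of $s$ have to be treated at once. They might interact badly over about $\log r$ consecutive digits. This is the source of the usual factor $\log\log q$.

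We order the constraints by $s$ instead, revealing $\alpha$ gradually as one does in random covering problems \cite{Kahane}. The surviving shifts are kept in a regular tree. Each new block of digits of $\alpha$ removes a small part of many levels of this tree. Lemma \ref{lem:main} shows that the new constraints are, with very high probability, evenly spread over the tree built earlier.

The blocks have length about $\sqrt{r/c}$. With this choice there are only $O(\sqrt{cr})$ levels and $O(\sqrt{cr})$ rounds acting on each level. We can therefore discard half of the branches at every active level in every round. The exceptional nodes can also be removed. Their removal costs a factor exponential in $\sqrt{cr}$, while their probability is exponentially small in $\sqrt{r/c}$.

Theorem \ref{MAIN2} uses the same lemma with shorter blocks. If there are many surviving shifts, independent blocks of digits of $\alpha$ and $\gamma$ would produce good approximations. Avoiding these approximations forces mutual information between the blocks. The total information is bounded, and this limits $c$. This way of adding up information is in the spirit of the entropy decrement argument in \cite{Tao}.

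\section{Bounding correlations}
All the Fourier analysis in this paper is contained in the following estimate.

\begin{lemma}\label{lem:main}
Let $\Phi$ be a test function with $\widehat\Phi$ supported in $[-K,K]^d$, where $K\ge1$. Let $t$ be large in terms of $\Phi$. Let $z$ be a shape and $R\ge1$ a power of two such that
\[
r\le t,\qquad \min_l2^{a_l}>2K,\qquad t^{-d}\le\kappa\le1,\qquad R\le\min\{2^{s-r},\,2^rt^{-2d-2}\}.
\]
Let $Q\subset[0,1)^{m\times n}$ and $P\subset[0,1)^m$ be dyadic cubes with sides at least $R2^{-s}$ and $R2^{-r}$ respectively. If $\phi\in L^2(Q)$ vanishes outside $\D_t^s$ and $\psi\in L^2(P)$, then
\[
\Big|\E_{Q\times P}\big(F_z(\alpha,\gamma)-\kappa\widehat\Phi(0)\big)\phi(\alpha)\psi(\gamma)\Big|\le t^{2d+4}R^{-1/2}\|\phi\|_2\|\psi\|_2.
\]
\end{lemma}

After permuting rows and columns, we may assume that $j_1=r$ and $a_1=s-r$. Put $\tau=t^{d+2}/\kappa$, so that $R\tau\le2^r$.

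\subsection{Spacing of the frequencies}
\begin{lemma}\label{lem:space}
Let $\alpha\in\D_t^s$ and $1\le W\le R$. Suppose that $h\in\Z^m\setminus\{0\}$ satisfies $|h_i|\le2K2^{j_i}$ for all $i$, and
\[
\|(\alpha^Th)_1\|\le3KW2^{-a_1},\qquad \|(\alpha^Th)_l\|\le2K2^{-a_l}\quad(l\ge2).
\]
Then $|h_1|>2^r/(W\tau)$.
\end{lemma}
\begin{proof}
Passing from $\alpha$ to a nearby member of $\D_t$ changes $(\alpha^Th)_l$ by $O(2^{r-s})=O(2^{-a_l})$. Also $|h|\le4^t$. The definition of $\D_t$ therefore gives
\[
t^{-d-1}\ll\max\{1,|h_1|\}\,2^{|j|-r}\,W2^{-|a|}=\max\{1,|h_1|\}\frac{W}{\kappa2^r}.
\]
For large $t$ this yields $\max\{1,|h_1|\}>2^r/(W\tau)\ge1$.
\end{proof}

\subsection{A bilinear estimate: proof of Lemma \ref{lem:main}}
\begin{proof}[Proof of Lemma \ref{lem:main}]
Split $P$ into cubes of side $R2^{-r}$. Split $Q$ into line segments of length $R2^{-s}$ along which only the entry $\alpha_{11}$ varies. By Fubini's theorem and the Cauchy--Schwarz inequality, it is enough to prove the estimate when $P$ is one such cube and $Q$ is one such segment.

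Poisson summation gives
\[
F_z(\alpha,\gamma)=\kappa\sum_{h\in\Z^m}\sum_{g\in\Z^n}\widehat\Phi\big(2^a(g-\alpha^Th),\,2^{-j}h\big)e(-h\cdot\gamma).
\]
Since $2^{a_l}>2K$, at most one $g$ contributes for each $h$, and $h=0$ contributes $\kappa\widehat\Phi(0)$. For $h\ne0$ with $|h_i|\le K2^{j_i}$ for all $i$, put
\[
Q_h=\{\alpha\in Q\cap\D_t^s:\ \|(\alpha^Th)_l\|\le K2^{-a_l}\text{ for all }l\}.
\]
Let $\Lambda$ be the set of such $h$ with $Q_h\ne\emptyset$. Write $\widehat\psi(h)=\E_P\psi(\gamma)e(-h\cdot\gamma)$. The quantity to be estimated is
\begin{equation}\label{eq:sum}
\ll\kappa\sum_{h\in\Lambda}|\widehat\psi(h)|\,\E_Q|\phi|1_{Q_h}.
\end{equation}

We use Lemma \ref{lem:space} three times. First, with $W=1$, it shows that $|h_1|>2^r/\tau$ for $h\in\Lambda$. As $\alpha$ runs over $Q$, the number $(\alpha^Th)_1$ therefore runs over an interval of length at least $R2^{-a_1}/\tau$. Since $R\le2^{a_1}$, we get
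\[
\E_Q1_{Q_h}\ll2^{-a_1}+\tau/R\ll\tau/R.
\]

Second, if $\alpha\in Q_h\cap Q_{h'}$ with $h\ne h'$, the lemma applied to $h-h'$ gives $|h_1-h_1'|>2^r/\tau$. So each $\alpha$ lies in $O(\tau)$ of the sets $Q_h$. These two facts give
\begin{equation}\label{eq:phi}
\sum_{h\in\Lambda}\big(\E_Q|\phi|1_{Q_h}\big)^2\ll\frac\tau R\sum_{h\in\Lambda}\E_Q|\phi|^21_{Q_h}\ll\frac{\tau^2}{R}\|\phi\|_2^2.
\end{equation}

Third, let $h\ne h'$ be any elements of $\Lambda$, and take $\alpha\in Q_h$. Along $Q$, the number $(\alpha^Th')_1$ varies by at most $KR2^{-a_1}$, and the other coordinates of $\alpha^Th'$ are constant. Thus the lemma applies to $h-h'$ with $W=R$, and $|h_1-h_1'|>2^r/(R\tau)$. Lemma \ref{lem:MV} in the variable $\gamma_1$ now gives
\[
\E_P\Big|\sum_{h\in\Lambda}c_he(h\cdot\gamma)\Big|^2\le(1+\tau)\sum_{h\in\Lambda}|c_h|^2.
\]
By duality, $\sum_{h\in\Lambda}|\widehat\psi(h)|^2\le(1+\tau)\|\psi\|_2^2$.

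Together with \eqref{eq:phi}, this bounds \eqref{eq:sum} by $O(\kappa\tau^{3/2}R^{-1/2}\|\phi\|_2\|\psi\|_2)$. Finally, $\kappa\tau^{3/2}\le t^{2d+3}$.
\end{proof}

\section{Proof of Theorem \ref{MAIN1}}
In this section $F_z$ is formed with $\Phi^+$. Fix an integer $M\ge12d$ and put $c=\epsilon/M$, where $\epsilon=\epsilon(m,n)>0$ is chosen in Step 1. We shall prove that for almost every $\alpha$,
\begin{equation}\label{eq:goal}
\dimH\Mad(\alpha,c)\ge m-2d/M.
\end{equation}
Since the sets $\Mad(\alpha,c)$ decrease as $c$ grows, this gives the theorem with $C=12dm/\epsilon$.

\subsubsection*{Step 1: Sorting the constraints}
Call a shape \emph{critical} if $a_l\ge2$ for all $l$ and
\begin{equation}\label{eq:crit}
|j|=\big\lfloor|a|+(d-2)\log|a|-\log(16^dc)\big\rfloor.
\end{equation}
Then $16^dc|a|^{2-d}\le\kappa<2\cdot16^dc|a|^{2-d}$.

We claim that if $L(\alpha,\gamma)<c$, then $\gamma\in H_z(\alpha)$ for infinitely many critical shapes $z$. Take a large $q$ for which the expression defining $L$ is less than $c$. Put $a_l=2+\lceil\log\max\{1,|q_l|\}\rceil$. Then $2^{|a|}\le8^n\Pi(q)$ and $|a|\le2\log\Pi(q)$. If $J$ denotes the right side of \eqref{eq:crit}, we obtain
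\[
\prod_i\|(\alpha q-\gamma)_i\|<8^n2^{d-2}c\,2^{-|a|}|a|^{2-d}\le2^{-J-m}.
\]
Hence there are integers $j_i\ge0$ with sum $J$ such that $\|(\alpha q-\gamma)_i\|\le2^{-j_i}$. This proves the claim.

All but finitely many critical shapes satisfy
\begin{equation}\label{eq:cone}
r/(2n)\le s-r\le2mr.
\end{equation}
Fix large $r$ and $s$. These determine the largest entries of $j$ and $a$. The right side of \eqref{eq:crit} is strictly increasing in $|a|$, so any one of the remaining $d-2$ entries is determined by the others. Thus there are $O(r^{d-3})$ critical shapes with these values of $r,s$. The sum of their $\kappa$ is $O(c/r)$.

Let $\mathcal Z_{w,p}$ be the set of critical shapes with
\[
M(p-1)^2<r\le Mp^2,\qquad M(w-1)^2<s\le Mw^2.
\]
For large $w$, this set is empty unless $w/d\le p\le w$, by \eqref{eq:cone} and the inequality $2m+1<d^2$. In this range the sum of $\kappa$ over $\mathcal Z_{w,p}$ is $O(Mp\cdot Mw\cdot c/(Mp^2))=O(\epsilon)$. We choose $\epsilon$ so that, for all large $w$ and all $p$,
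\begin{equation}\label{eq:small}
\widehat{\Phi^+}(0)\sum_{z\in\mathcal Z_{w,p}}\kappa(z)\le2^{-9}.
\end{equation}

A \emph{cube of level $p$} means a dyadic cube of side $2^{-Mp^2}$, in the space of matrices or of shifts. A cube $J\subset[0,1)^m$ of level $p$ is \emph{$w$-marked} if its closure meets $H_z(\alpha')$ for some $z\in\mathcal Z_{w,p}$ and some $\alpha'$ in the cube of level $w$ containing $\alpha$. If $q$ is the corresponding integer vector, then every $\gamma\in J$ satisfies $\|(\alpha q-\gamma)_i\|\le(n+2)2^{-j_i}$. Therefore
\begin{equation}\label{eq:marked}
\sum_{z\in\mathcal Z_{w,p}}F_z(\alpha,\gamma)\ge1\quad\text{on every $w$-marked cube of level $p$.}
\end{equation}

\subsubsection*{Step 2: Constructing the trees}
Let $w_0$ be large in terms of $M$. Put $\rho_w=\lceil w/d\rceil-2$ and
\[
N_w(p)=\#\{v: w_0<v\le w,\ \rho_v<p\le v\}.
\]
Each $v$ counted here is at most $d(p+1)$, so $N_w(p)\le\min\{w,2dp\}$.

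We construct decreasing sets $E_w=E_w(\alpha)$, starting with $E_w=[0,1)^m$ for $w\le w_0$. A \emph{node} of $E_w$ is a cube of some level that meets $E_w$. The sets will have the following properties.
\begin{enumerate}
\item[(a)] $E_w$ is a union of cubes of level $w$. It depends only on the cube of level $w$ containing $\alpha$.
\item[(b)] If $w>w_0$, no node of $E_w$ is $w$-marked.
\item[(c)] If $p>\rho_w$, then in every node of level $p-1$, the proportion of subcubes of level $p$ that are nodes is exactly $2^{-N_w(p)}$.
\end{enumerate}

Suppose that $E_{w-1}$ has been constructed. Call its nodes of level $\rho_w$ \emph{roots}. Below each root, the nodes of levels up to $w$ form a tree of height $w-\rho_w\le w$. By (c), a node of level $p-1$ has $2^{mM(2p-1)-N_{w-1}(p)}$ children, which is an even number. All $w$-marked nodes have level at least $\rho_w+2$. So we are in the setting of Lemma \ref{lem:tree}.

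Discard every root $I$ with $\beta(I)\ge4^{-w}$. Below each remaining root take the subtree provided by Lemma \ref{lem:tree}, making all choices by a fixed rule. Let $E_w$ be the union of the leaves of these subtrees. Properties (a), (b) and (c) hold.

Let $\nu_w$ be Lebesgue measure on $E_w$ multiplied by $2^{\sum_pN_w(p)}$. A root that is kept has the same mass under $\nu_w$ as under $\nu_{w-1}$. Hence the total mass $\|\nu_w\|$ is non-increasing and at most $1$. By (c), the nodes of a given level below a root have equal $\nu_{w-1}$-mass. It follows that
\begin{equation}\label{eq:loss}
\|\nu_{w-1}\|-\|\nu_w\|\le4^w\sum_{I\text{ root}}\nu_{w-1}(I)\beta(I)=4^w\sum_{P\text{ bad}}\nu_{w-1}(P).
\end{equation}
We also have $\nu_{w-1}\le2^w\nu_{w-2}$.

\subsubsection*{Step 3: Using Lemma \ref{lem:main}}
Let $w>w_0$, put $t=Mw^2$, and fix a cube $Q$ of matrices of level $w-2$. By (a), the set $E_{w-2}$ is the same for all $\alpha\in Q$.

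Let $w/d\le p\le w$, and let $P$ be a node of $E_{w-2}$ of level $p-2$. Let $V$ be the union of its grandchildren in $E_{w-2}$, and put $\psi=1_V|P|/|V|$. Then $\E_P\psi=1$, and (c) gives $\|\psi\|_2\le2^w$.

Let $\phi$ be the indicator of the set of $\alpha\in Q\cap\D_t$ for which $P$ is a bad node of $E_{w-1}$ in round $w$. For such $\alpha$, at least a quarter of the grandchildren of $P$ in $E_{w-2}$ remain in $E_{w-1}$. So more than $2^{-8}$ of the cubes forming $V$ are $w$-marked. By \eqref{eq:small} and \eqref{eq:marked},
\[
2^{-9}\E_Q\phi\le\sum_{z\in\mathcal Z_{w,p}}\E_{Q\times P}\big(F_z-\kappa(z)\widehat{\Phi^+}(0)\big)\phi\psi.
\]

Apply Lemma \ref{lem:main} with $K=1$ and $R=2^{Mp}\ge2^{12w}$. The cubes are large enough, since
\[
r-M(p-2)^2\ge M(2p-3)\ge Mp,\qquad s-M(w-2)^2\ge M(2w-3)\ge Mp.
\]
The other hypotheses follow from \eqref{eq:crit}, \eqref{eq:cone} and $r>M(p-1)^2$ when $w_0$ is large. There are at most $(t+1)^d$ shapes in the sum, so
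\[
\E_Q\phi\le2^9(t+1)^dt^{2d+4}2^{-6w}2^w\le2^{-4w}.
\]
At each level the nodes $P$ have total $\nu_{w-2}$-mass at most $1$, and there are at most $w$ levels. Integrating \eqref{eq:loss} and summing over $Q$, we obtain
\[
\int_{\D_{Mw^2}}\big(\|\nu_{w-1}\|-\|\nu_w\|\big)\,d\alpha\le4^w\,2^w\,w\,2^{-4w}=w2^{-w}.
\]

By Lemma \ref{lem:dioph}, the measure of $\bigcap_{w>w_0}\D_{Mw^2}$ tends to $1$ as $w_0\to\infty$. Markov's inequality now shows that
\begin{equation}\label{eq:mass}
\lim_{w\to\infty}\|\nu_w\|\ge1/2
\end{equation}
for all $\alpha$ outside a set whose measure tends to zero as $w_0\to\infty$.

\subsubsection*{Step 4: The dimension}
Suppose that $\alpha$ satisfies \eqref{eq:mass}, and let $\nu$ be a weak limit point of the measures $\nu_w$. It has mass at least $1/2$ and is supported on $\bigcap_w\overline{E_w}$. By (b), a point of this intersection avoids $H_z(\alpha)$ for every critical shape with $s>Mw_0^2$. By Step 1, the support of $\nu$ lies in $\Mad(\alpha,c)$.

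Let $J$ be a cube of level $p$. If $\rho_w\le p$, then (c) gives
\[
\nu_w(J)\le|J|\,2^{\sum_{i\le p}N_w(i)}\le2^{-(m-2d/M)Mp^2}.
\]
If $\rho_w>p$, then $\nu_w(J)\le\nu_{w-1}(J)$. So the bound holds for every $w$. Since $(p+1)^2/p^2\to1$, the mass distribution principle gives \eqref{eq:goal}. Letting $w_0\to\infty$ proves \eqref{eq:goal} for almost every $\alpha$.\qed

\section{Pairs of real numbers, proof of Theorem \ref{MAIN2}}
Here $m=2$, $n=1$, and $F_z$ is formed with $\Phi^-$. Fix $c>0$ and $0<\theta<2$. Let $t$ be a power of two that is large in terms of $c$ and $\theta$. Put
\[
B=\lceil240\theta^{-1}\log t\rceil,\qquad b=\lfloor\tfrac1{20}\log t\rfloor,\qquad T=\lfloor t/B\rfloor.
\]
Let $\kappa$ be the power of two in $(c/(80t),c/(40t)]$. Let $U$ be the largest even integer not exceeding $\theta T/10$. We write $A_w$ for the dyadic square of side $2^{-wB}$ containing $\alpha$, and $\Gamma_p$ for the dyadic square of side $2^{-pB}$ containing $\gamma$. Define
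\[
Y_t(\alpha)=\{\gamma\in[0,1)^2:\ q\log q\,\|q\alpha_1-\gamma_1\|\|q\alpha_2-\gamma_2\|\ge c/2\text{ for all }q\ge t\}.
\]
These sets increase with $t$, and their union contains $\Mad(\alpha,c)$ modulo $\Z^2$.

\subsubsection*{Step 1: Choosing disjoint constraints}
Consider the set of \emph{cells}
\[
\mathcal C=\{(2p+u,p):\ 1\le u\le U,\ U+2\le p\le T\}.
\]
To a cell $(w,p)$ we attach $b^2$ shapes of the \emph{first kind}. They are indexed by $pB-b<r\le pB$ and $wB-b<s\le wB$, and are given by
\[
a=s-r,\qquad j_1=r,\qquad j_2=s-2r+\log(1/\kappa).
\]
They satisfy $0<j_2\le(p-1)B<r\le t$ and $2^{a-|j|}=\kappa$, in agreement with our notation. Shapes of the \emph{second kind} are obtained by exchanging $j_1$ and $j_2$.

For either kind, let $a^*$ be the largest value of $a$ and $j_i^*$ the smallest value of $j_i$ in the cell. Then $2^{a^*-|j^*|}\le2^{6b}\kappa$. Call $A_w$ \emph{crowded} for the cell if, for one of the two kinds, some $\alpha'\in A_w$ and some $1\le q\le2^{a^*}$ satisfy $\|q\alpha_i'\|\le2^{-j_i^*}$ for $i=1,2$.

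In that case $\|q\alpha_i\|\le2^{1-j_i^*}$ throughout $A_w$. So the crowded squares have total area at most $32\cdot2^{6b}\kappa\le t^{-1/2}$. Let $\mathcal G_t$ be the set of $\alpha\in\D_t$ for which $A_w$ is crowded for at most $t^{-1/4}\#\mathcal C$ cells. As $t$ runs over powers of two, Markov's inequality, the Borel--Cantelli lemma and Lemma \ref{lem:dioph} show that almost every $\alpha$ lies in $\mathcal G_t$ for all large $t$. Put
\[
S_t=\{(\alpha,\gamma):\ \alpha\in\mathcal G_t,\ \Gamma_T\cap Y_t(\alpha)\ne\emptyset\}.
\]
In Steps 2 and 3 we assume that
\begin{equation}\label{eq:large}
|S_t|\ge2^{-(2-\theta)TB},
\end{equation}
and deduce that $c_0c\theta^4\le2-\theta$.

\subsubsection*{Step 2: The entropy of the blocks}
Choose $(\alpha,\gamma)$ uniformly from $S_t$. Define
\begin{align*}
\eta(w,p)&=\mathrm H(\Gamma_p\mid A_{w-1},\Gamma_{p-1}),\\
\delta(w,p)&=2B-\mathrm H(A_w\mid A_{w-1},\Gamma_{p-1}),\\
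\iota(w,p)&=\mathrm I(A_w;\Gamma_p\mid A_{w-1},\Gamma_{p-1}),
\end{align*}
and put $\omega=\eta-2\delta$. By \eqref{eq:large}, $\mathrm H(A_{3T},\Gamma_T)\ge(6+\theta)TB$. The chain rule gives
\begin{equation}\label{eq:budget}
\sum_{\mathcal C}\iota\le\mathrm I(A_{3T};\Gamma_T)\le(2-\theta)TB.
\end{equation}

Let $G(w,p)=\mathrm H(A_w,\Gamma_p)-2wB$. This is non-increasing in $w$ and at most $2pB$. Also $G(w,T)\ge\theta TB$ for $w\le3T$. Since $\eta$ is non-increasing in $w$,
\begin{align*}
G(w+1,p)-G(w-1,p-1)&=\eta(w+2,p)-\delta(w,p)-\delta(w+1,p)\\
&\le\tfrac12\big(\omega(w,p)+\omega(w+1,p)\big).
\end{align*}
Take $w=2p+u$ with $u<U$ odd, and sum over $U+2\le p\le T$. The left side telescopes to at least $\theta TB-2(U+1)B\ge\frac34\theta TB$. Summing over the $U/2$ values of $u$ gives
\begin{equation}\label{eq:omega}
\sum_{\mathcal C}\omega\ge\tfrac34\theta UTB.
\end{equation}

\subsubsection*{Step 3: The information in one cell}
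Let $\sigma(w,p)$ be the probability that $A_w$ is crowded for the cell $(w,p)$. We claim that
\begin{equation}\label{eq:cell}
\iota\ge b^2\kappa\widehat{\Phi^-}(0)\Big(\frac{\omega}{2B}-\frac\theta8-\sigma-o(1)\Big),
\end{equation}
where $o(1)\to0$ as $t\to\infty$, uniformly over the cells. The inequality is linear in $\iota,\eta,\delta,\sigma$. It is therefore enough to prove it after conditioning on $A_{w-1}=Q$ and $\Gamma_{p-1}=P$. We keep the same letters for the conditional quantities.

The square $\Gamma_p$ is a product of two intervals, and one of them has entropy at least $\eta/2$. By symmetry, suppose that it is the first, denoted by $\Gamma_p'$. We use the shapes of the first kind.

Let $\phi(\alpha)$ be $2^{2B}$ times the probability of the value of $A_w$ containing $\alpha$. Let $\psi(\gamma)$ be $2^B$ times the probability of the value of $\Gamma_p'$ containing $\gamma_1$. Then $\phi\psi$ is the density of a probability measure $\pi$ on $Q\times P$. Under $\pi$, the variables $A_w$ and $\Gamma_p'$ are independent and keep their original laws. Note that $\phi$ vanishes outside $\D_t^s$ for every $s\le wB$.

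Since $x\log(1/x)\le1$, the function $Z=\log^+\phi+\log^+\psi$ satisfies
\[
\int Z\,d\pi\le\delta+(B-\eta/2)+2=B-\omega/2+2.
\]
Put $Z_0=(1-\theta/8)B$. Markov's inequality gives $\pi(Z\le Z_0)\ge\omega/(2B)-\theta/8-2/B$. For $0\le i\le2B$, put
\begin{align*}
Q_i&=\{\alpha\in Q:\ A_w\text{ is not crowded},\ \lceil\log^+\phi\rceil=i\},\\
P_i&=\{\gamma\in P:\ \log^+\psi\le Z_0+1-i\}.
\end{align*}
The disjoint union $\Omega=\bigcup_iQ_i\times P_i$ then satisfies
\begin{equation}\label{eq:Omega}
\pi(\Omega)\ge\frac{\omega}{2B}-\frac\theta8-\frac2B-\sigma.
\end{equation}

We have $\|\phi1_{Q_i}\|_2^2\|\psi1_{P_i}\|_2^2\le2^{Z_0+1}$. Apply Lemma \ref{lem:main} to these functions with $R=2^{B-b}$. For each $i$ the error is at most $t^{10}2^{(b+1)/2}2^{-\theta B/16}\le t^{-4}$. Thus each of our shapes $z$ satisfies
\begin{equation}\label{eq:first}
\int_\Omega F_z\,d\pi\ge\kappa\widehat{\Phi^-}(0)\pi(\Omega)-t^{-3}.
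\end{equation}

Say that $(q,z)$ is a \emph{hit} at $(\alpha,\gamma)$ if $2^{a-1}<q<2^a$ and the fractional part of $q\alpha_i-\gamma_i$ lies in $(2^{-j_i-1},2^{-j_i})$ for $i=1,2$. The sum $\sum_zF_z$ is at most the number of hits. The integer $q$ determines the shape of a hit. If there are hits with two different integers, their difference shows that $A_w$ is crowded. So there is at most one hit at each point of $\Omega$.

Let $\mathcal E$ be the set of values of $(A_w,\Gamma_p')$ taken at points of $Q\times P$ that have a hit. We have shown that
\begin{equation}\label{eq:E}
\pi(\mathcal E)\ge\sum_z\int_\Omega F_z\,d\pi.
\end{equation}

On the other hand, let $(q,z)$ be a hit at some point of $Q\times P$. Every $(\alpha,\gamma)\in Q\times P$ with the same value of $(A_w,\Gamma_p')$ satisfies $\|q\alpha_i-\gamma_i\|\le3\cdot2^{-j_i}$ for $i=1,2$. For $i=2$ this uses $j_2\le(p-1)B$. Since $t\le q\le2^{2t}$ and
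\[
q\log q\,\|q\alpha_1-\gamma_1\|\|q\alpha_2-\gamma_2\|\le18t\kappa<c/2,
\]
no such point has $\gamma\in Y_t(\alpha)$. As $p\le T$, no such point belongs to $S_t$. Hence $\mathcal E$ has probability zero under the true law. By \eqref{eq:info} we get $\iota\ge\pi(\mathcal E)$. Now \eqref{eq:cell} follows from \eqref{eq:Omega}, \eqref{eq:first} and \eqref{eq:E}.

Sum \eqref{eq:cell} over the cells. We have $\#\mathcal C\le UT$, and $\sum_{\mathcal C}\sigma\le t^{-1/4}UT$ by the definition of $\mathcal G_t$. From \eqref{eq:budget} and \eqref{eq:omega},
\[
(2-\theta)TB\ge b^2\kappa\widehat{\Phi^-}(0)\,UT\big(\theta/4-o(1)\big).
\]
Here $b/B\gg\theta$, $U\gg\theta t/B$ and $\kappa\gg c/t$. Therefore $2-\theta\ge c_0c\theta^4$ for an absolute constant $c_0>0$.

\subsubsection*{Step 4: The dimension}
Suppose that $c_0c\theta^4>2-\theta$. Then \eqref{eq:large} fails for all large $t$. Let $\mathcal N_t(\alpha)$ be the number of dyadic squares of side $2^{-TB}$ that meet $Y_t(\alpha)$. We have
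\[
\int_{\mathcal G_t}\mathcal N_t(\alpha)\,d\alpha=2^{2TB}|S_t|<2^{\theta TB}.
\]
By the Borel--Cantelli lemma, almost every $\alpha$ satisfies $\mathcal N_t(\alpha)\le t2^{\theta TB}$ for all large powers of two $t$. The sets $Y_t(\alpha)$ increase and $TB/t\to1$, so each of them has Hausdorff dimension at most $\theta$. Thus $\dimH\Mad(\alpha,c)\le\theta$.

For almost every $\alpha$, this holds simultaneously for all rational $c>0$ and $\theta\in(0,2)$ with $c_0c\theta^4>2-\theta$. If the inequality in Theorem \ref{MAIN2} failed for some $c$, slightly smaller rational values of $c$ and of the dimension would give a contradiction.\qed

\section{A zero--full dimension law}
\begin{proof}[Proof of Corollary \ref{COR}]
Let $\alpha$ satisfy the conclusions of both theorems.

If $\liminf f(q)/\log q>0$, then \eqref{eq:f} fails on $\Mad(\alpha,c)$ for every $c>0$. Theorem \ref{MAIN1} gives dimension $2$. If $f(q)/\log q\to0$, then every shift for which \eqref{eq:f} fails has $L(\alpha,\gamma)=\infty$. By Theorem \ref{MAIN2}, these shifts form a set of dimension at most $(2/(c_0c))^{1/4}$ for every $c>0$. So the dimension is $0$.

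Finally, if $c\le1/C$, then $\dimH\Mad(\alpha,c)\ge1$. The two theorems then give
\[
c_0c\le2-\dimH\Mad(\alpha,c)\le Cc.\qedhere
\]
\end{proof}

\end{document}
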